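\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\H}{\mathbb H}
\newcommand{\Herm}{\operatorname{Herm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\sS}{\mathsf S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Sharp distortion exponents in the trace class]{Measurements, convexity and
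the sharp distortion exponents of Heisenberg groups in the trace class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to powers of $\log\log r$, the least distortion with which the
ball of radius $r$ in a discrete Heisenberg group embeds in the trace class
$S_1$. It is $(\log r)^{1/4}$ in dimension three and $(\log r)^{1/2}$ in every
higher dimension. This follows from an extension of the vertical versus
horizontal inequalities of Naor and Young to matrix-valued functions, with
constants independent of the size of the matrices, for all exponents above the
critical one. The main tool is a substitute for the cut decomposition: a tuple
of random matrices which nearly gives equality in Jensen's inequality for a
certain convex function splits into pieces of nearly constant direction, with
errors of the order of the square root of the Jensen gap.
\end{abstract}

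\maketitle
{\small\tableofcontents}

\section{Introduction}
\label{sec-intro}

Cheeger and Kleiner proved that the Heisenberg group has no bi-Lipschitz
embedding in $L^1$ \cite{ckbv,ckmono}. The quantitative form of this theorem,
which is what matters for the Sparsest Cut problem \cite{leenaor}, was begun in
\cite{ckn} and completed by Naor and Young \cite{ny1,ny2}. Each of these proofs
starts by writing an $L^1$ metric as a superposition of cut metrics, and then
studies the cuts. In this paper the target is the trace class $S_1$, the space of
operators on $\ell^2$ with finite nuclear norm. It contains $\ell^1$, it has no
bi-Lipschitz embedding in $L^1$, and so its metric is not a superposition of cuts.
Whether Heisenberg groups embed in it is recorded as an open question in
\cite[Section 1.3]{nps}. We go after the rate of distortion, and show that the
exponents found by Naor and Young are also the correct ones for $S_1$.

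\subsection*{An approach to Lipschitz maps into $S_1$}
The idea of \cite{ckmono} is that a Lipschitz map becomes geodesic along lines at
small scales, and that equality in the triangle inequality forces each cut to be
monotone. We keep the first half of this idea in a more flexible form. Let $\Phi$
be a convex function of the horizontal gradient. As one averages the gradient
over larger and larger scales, the mean of $\Phi$ decreases. Hence at most scales
Jensen's inequality for $\Phi$ is nearly an equality. We are free to choose
$\Phi$, and we design it so that near equality produces a quantum measurement.
The outcomes of this measurement take the place of the cuts.

\subsection*{Lipschitz maps from the Heisenberg groups}
Let $\H=\H^{2k+1}$ be the Heisenberg group of dimension $2k+1$, let $Z$ generate
its center, and let $\nabla$ be the horizontal gradient. We write $\|\cdot\|$ for
the nuclear norm. Throughout,
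$$
p=4\quad\text{if }k=1,\qquad p=2\quad\text{if }k\geq 2 .
$$

\begin{theorem}
\label{thm-main}
There is a constant $C=C(k)$ such that for every smooth compactly supported
$f:\H\to S_1$ and every set $\mathcal J$ of $N\geq2$ integers,
$$
\frac1N\sum_{j\in\mathcal J}\int_\H\frac{\|f(g\exp 4^jZ)-f(g)\|}{2^j}\,dg
\;\leq\;C\,\frac{(\log N)^C}{N^{1/p}}\int_\H\|\nabla f\|\,dg .
$$
Moreover, for every $q>p$,
\begin{equation}
\label{eqn-vvh}
\left(\int_0^\infty\Big(\int_\H\frac{\|f(g\exp tZ)-f(g)\|}{\sqrt t}\,dg\Big)^q
\frac{dt}t\right)^{1/q}\leq C(k,q)\int_\H\|\nabla f\|\,dg .
\end{equation}
\end{theorem}

Let $\mathcal B_r$ be the ball of radius $r$ in the discrete Heisenberg group of
dimension $2k+1$, with its word metric. Let $c_{S_1}(X)$ be the infimal
distortion of an embedding of a metric space $X$ in $S_1$.

\begin{corollary}
\label{cor-balls}
For $r\geq16$,
$$
\frac{(\log r)^{1/p}}{C(\log\log r)^C}\;\leq\;c_{S_1}(\mathcal B_r)\;\leq\;
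C(\log r)^{1/p}.
$$
\end{corollary}

The upper bounds hold already in $\ell^1$ and are known. They show that the
exponent $1/p$ in Theorem \ref{thm-main} cannot be improved. Taking $k=2$ settles
the exponent in two extremal problems.

\begin{corollary}
\label{cor-extremal}
The supremum of $c_{S_1}(X)$ over $N$-point metric spaces of negative type is
$(\log N)^{1/2+o(1)}$. The same holds for $N$-point spaces whose doubling
constant is at most a fixed, sufficiently large number.
\end{corollary}

\subsection*{Discussion of the proof}
Let $\Herm_n$ be the space of Hermitian $n\times n$ matrices. For
$u=(u_1,\dots,u_m)\in\Herm_n^m$ and $\xi\in\R^m$, put $\|u\|=\sum\|u_j\|$ and
$\xi\cdot u=\sum\xi_ju_j$. Linear maps act on tuples componentwise. If $u$ is an
integrable function on a finite measure space $\Omega$, $\Phi$ is convex and
positively homogeneous, and $\kappa:\Omega\to\R$ is bounded and measurable, put
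$$
\gap(\Phi,u)=\int\Phi(u)-\Phi\Big(\int u\Big)\geq0,\qquad
u[\kappa]=\int\kappa\,u .
$$
Our substitute for the cut decomposition is the following. Its constants depend
only on $m$.

\begin{theorem}
\label{thm-structure}
Let $0<\eps\leq\eta\leq\frac12$ and $L=\log_2(1/\eps)$. There is a convex,
positively homogeneous function $\Phi$ on $\Herm_n^m$, with
$0\leq\Phi\leq C\|\cdot\|$, which has the following property. Let
$u:\Omega\to\Herm_n^m$ be integrable and let $M=\int\|u\|$. Then there are
finitely many linear maps $T_i:\Herm_n\to\Herm_{n_i}$, unit vectors
$\nu_i\in\R^m$, and a function $\err:\Omega\to[0,\infty)$ such that
$$
\sum_i\|T_ia\|\leq C\|a\|,\qquad
\int\err\leq C\big(LM(\gap(\Phi,u)+\eps^2M)\big)^{1/2},
$$
and such that for all bounded $\kappa$ and all unit vectors $\xi_i\perp\nu_i$,
\begin{align}
\|u[\kappa]\|&\leq C\sum_i\|T_iu[\kappa]\|+\eta^{-1}\int|\kappa|\err,
\tag{A}\\
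\sum_i\|T_i(\xi_i\cdot u[\kappa])\|&\leq C\eta\,\|u[\kappa]\|+\int|\kappa|\err .
\tag{B}
\end{align}
\end{theorem}

Thus the pieces $T_iu$ together detect all fluctuations of $u$, while the $i$-th
piece points in the fixed direction $\nu_i$ up to an angle $\eta$. The sharp
exponents come from the form of the errors. They are linear in the square root of
the gap, and the error in (B) does not grow as $\eta$ decreases.

To build $\Phi$, we maximize a sum of three terms over all measurements whose
outcomes are labelled by directions. The first rewards the measurement for
finding the direction of $u$. The second is an entropy; when its gap is small the
measurement can be approximately reversed \cite{jrsww}, and this leads to (A).
The third is a fidelity, and leads to (B). The last two terms change only about
linearly when a small amount of mass is moved between outcomes. For this reason
an optimal measurement gives the wrong label to almost no mass. The entropy
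applies only to positive matrices, so we also need a polar decomposition of $u$
which survives being optimized along with the measurement.

We apply Theorem \ref{thm-structure} to $u=\nabla f$ and cut the vertical
oscillation of $f$ into horizontal frequency bands. If $k\geq2$, the hyperplane
$\nu_i^\perp$ contains two directions whose bracket is $Z$, and each band is
estimated directly by (A) and (B). If $k=1$ we use long thin rectangles, and bound
each band by a higher one.

\subsection*{Comparison with earlier work}
For real-valued $f$, the inequality (\ref{eqn-vvh}) holds also at $q=p$. This is
the main theorem of \cite{ny1} for $k\geq2$ and of \cite{ny2} for $k=1$. Both are
proved by corona decompositions of the boundaries of sets, and the scalar
inequality passes to $L^1$-valued maps by integration, but not to $S_1$. The
earlier bound in \cite{ckn} is an unspecified power of $\log r$. Qualitative
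nonembedding in $L^1$ was extended to all nonabelian Carnot groups in
\cite{eglnn}. Our argument uses no sets of finite perimeter, so even for $L^1$ it
gives a different derivation of the exponents $\frac14$ and $\frac12$.

For uniformly convex targets see \cite{ant,laffnaor}; the iterated logarithm in
\cite{ant} has the same origin as one of ours, namely that a window of scales is
used in place of a single scale. For subspaces of $S_1$ of finite dimension,
\cite{nps} leads to inequalities whose constants grow with the dimension. We know
of no published lower bound for $c_{S_1}(\mathcal B_r)$ that tends to infinity.

Several ideas are borrowed. Selecting a scale by means of a monotone convex
quantity goes back to martingale cotype \cite{pisier}, and is used in
\cite{ckn}. Optimizing a linear reward over measurements is the basic problem of
quantum decision theory \cite{holevo}. The picture behind Theorem
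\ref{thm-structure} is the decomposition of Koashi and Imoto \cite{ki}, and our
continuity estimates for entropy are in the style of \cite{winter}. The one deep
result that we quote in the proof of Theorem \ref{thm-main} is the recovery
inequality of \cite{jrsww}.

\subsection*{Further questions}
We do not reach the endpoint $q=p$, and so we do not remove the iterated
logarithm in Corollary \ref{cor-balls}. Our results pass to every Banach space
finitely representable in $S_1$, but we do not treat preduals of general von
Neumann algebras.

\subsection*{Organization of the paper}
Section \ref{sec-prelim} contains facts about convolution, entropy and fidelity.
In Section \ref{sec-measurement} we choose the measurement, and in Section
\ref{sec-structure} we prove Theorem \ref{thm-structure}. Section
\ref{sec-seminorms} transfers that theorem to the group. Section
\ref{sec-onescale} contains the estimate at a single scale. In Section
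\ref{sec-proofmain} we sum over scales and deduce the corollaries.

\section{Preliminaries}
\label{sec-prelim}

The letters $C,c$ denote positive constants which depend only on $k$, or on the
length of the tuples involved. They never depend on the size of the matrices or
on $\eps,\eta$. The operator norm is $\|\cdot\|_\op$, and $a_+$ is the positive
part of a Hermitian matrix $a$.

\subsection{The Heisenberg group}
Let $m=2k$ and let $\omega$ be the standard symplectic form on $\R^m$. Then
$\H=\R^m\times\R$ with
$(x,t)(x',t')=(x+x',t+t'+\frac12\omega(x,x'))$. For $\xi\in\R^m$ let $X_\xi$ be
the corresponding left invariant vector field, so that
$[X_\xi,X_\zeta]=\omega(\xi,\zeta)Z$. We put $\nabla=(X_1,\dots,X_m)$, using the
standard basis. Let $d$ be the Carnot--Carath\'eodory metric, $|g|=d(e,g)$, and
$Q=2k+2$. Let $s_\alpha$ be the automorphism which multiplies distances by
$\alpha$.

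For a function $\phi$ on $\H$ with scalar or matrix values, put
$\|\phi\|_1=\int\|\phi(g)\|\,dg$ and $\pi(h)\phi(g)=\phi(gh)$. For a real kernel
$\kappa$ put $\pi(\kappa)=\int\kappa(h)\pi(h)\,dh$ and
$\kappa^\alpha=\alpha^Q\kappa\circ s_\alpha$. Integration by parts and the
formula for the adjoint action give
\begin{equation}
\label{eqn-commute}
\pi(\kappa)X_\xi=-\pi(X_\xi\kappa),\qquad
X_\xi\pi(\kappa)=\pi(\kappa)X_\xi+\pi\big(\omega(\xi,x)\kappa\big)Z .
\end{equation}
Fix an even function $\psi\in C_c^\infty(\H)$ with $\psi\geq0$ and $\int\psi=1$.
Since $\|\pi(h)\phi-\phi\|_1\leq|h|\,\|\nabla\phi\|_1$, we have
\begin{equation}
\label{eqn-mollify}
\|\kappa*\psi^\beta-\kappa\|_1\leq C\beta^{-1}\|\nabla\kappa\|_1 .
\end{equation}

If $\kappa\in C_c^\infty(\H)$ has integral zero, it is a Euclidean divergence of
a compactly supported field. As $Z$ is a commutator, it follows that
$\kappa=\sum X_j\kappa_j$ with $\kappa_j\in C_c^\infty(\H)$. Then
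\begin{equation}
\label{eqn-divergence}
\pi(\kappa^\alpha)=-\alpha^{-1}\sum_j\pi(\kappa_j^\alpha)X_j .
\end{equation}
We fix a finite set $\cK\subset C_c^\infty(\H)$ which contains $\psi$, the
functions $X_j\psi$, and a choice of the $\kappa_j$ for each of the kernels
$\kappa=x_l\psi$ and $\kappa=2^Q\psi\circ s_2-\psi$.

A {\bf vertical convolution} is an operator $\int\varphi(t)\pi(\exp tZ)\,dt$,
where $\varphi$ is a real Schwartz function of integral zero. It commutes with
all $\pi(h)$. Fix an even smooth function $\chi$, supported in
$\{\frac12\leq|s|\leq2\}$, with $\sum_j\chi(2^js)=1$ for $s\neq0$. Let $\Delta_j$
be the vertical convolution with $\hat\varphi(s)=\chi(2^js)$, and let
$\Delta=\Delta_0$. There are vertical convolutions $\Delta',\Delta'',\Delta'''$
such that
\begin{equation}
\label{eqn-reproduce}
\Delta=\Delta'\Delta,\qquad Z\Delta=\Delta''\Delta,\qquad
\Delta=\Delta'''Z\Delta .
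\end{equation}

\subsection{Measurements and entropy}
A {\bf measurement} on $\C^n$ with outcomes in a finite set $\Sigma$ is a family
of linear maps $W_v:\C^n\to\C^{n_v}$, $v\in\Sigma$, with $\sum W_v^*W_v=1$. The
dimensions $n_v$ are arbitrary. For Hermitian $a$ we have
$\sum\|W_vaW_v^*\|\leq\|a\|$.

For $P\geq0$ let $\sS(P)=-\tr P\log P$. Operator monotonicity of the logarithm
and concavity of $\sS$ give the standard bounds
\begin{equation}
\label{eqn-entropy}
0\leq\sum_{i=1}^J\sS(P_i)-\sS\Big(\sum_{i=1}^JP_i\Big)
\leq\sum_{i=1}^J\tr P_i\,\log\frac{\tr\sum_lP_l}{\tr P_i}
\leq\log J\sum_{i=1}^J\tr P_i .
\end{equation}
When $J=2$, the inequality $\log s\leq s-1$ shows that the third expression is at
most
\begin{equation}
\label{eqn-binary}
\log(\eps^{-2})\tr P_2+\eps^2\tr(P_1+P_2).
\end{equation}
Given a measurement $W$, put
$$
H_W(P)=\sum_v\sS(W_vPW_v^*)-\sS(P)=\sum_v\sS(P^{1/2}W_v^*W_vP^{1/2})-\sS(P).
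$$
This is the relative entropy of the block matrix $(W_vPW_{v'}^*)$ with respect to
its block diagonal. So $H_W$ is convex and positively homogeneous. By
(\ref{eqn-entropy}), $0\leq H_W(P)\leq\log|\Sigma|\tr P$. Using subadditivity of
$H_W$ for the upper bound, and (\ref{eqn-entropy}), (\ref{eqn-binary}) for the
lower bound, we get for $P,P'\geq0$
\begin{equation}
\label{eqn-Hlip}
|H_W(P+P')-H_W(P)|\leq\log(|\Sigma|\eps^{-2})\tr P'+\eps^2\tr(P+P').
\end{equation}

Write $\Ent(\rho|\sigma)=\tr\rho(\log\rho-\log\sigma)$. We use the following
theorem of Junge, Renner, Sutter, Wilde and Winter
\cite[Theorem 2.1 and Remark 2.2]{jrsww}.

\begin{theorem}
\label{thm-recovery}
Let $\mathcal P$ be a completely positive trace preserving map between matrix
algebras, and let $\sigma$ be a density matrix. There is a completely positive,
trace nonincreasing map $\mathcal R$ such that every density matrix $\rho$
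supported on the support of $\sigma$ satisfies
$$
\Ent(\rho|\sigma)-\Ent(\mathcal P\rho|\mathcal P\sigma)\geq
-2\log\|\rho^{1/2}(\mathcal R\mathcal P\rho)^{1/2}\| .
$$
\end{theorem}

By the Fuchs--van de Graaf inequality, the right hand side is at least
$\frac14\|\rho-\mathcal R\mathcal P\rho\|^2$. Now let $P$ be a simple function
with positive semidefinite values, and let $\mathcal Pa=\bigoplus_vW_vaW_v^*$.
Take $\sigma$ proportional to $\int P$ and $\rho=P/\tr P$. The integral of
$\tr P$ times the left hand side equals $\gap(H_W,P)$. By Cauchy--Schwarz,
\begin{equation}
\label{eqn-recovery}
\int\|P-\mathcal R\mathcal PP\|\leq2\Big(\gap(H_W,P)\int\tr P\Big)^{1/2}.
\end{equation}
The map $\mathcal R$ does not increase the nuclear norm of Hermitian matrices.

\subsection{A convex function built from the fidelity}
For Hermitian matrices $\rho,B,K$ with $\frac12\leq K\leq2$, put
$$
\ell_K(\rho,B)=\tr\rho-\tfrac12\tr\big(K(\rho+B)+K^{-1}(\rho-B)\big),
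\qquad F=\max_K\ell_K .
$$
Call $K$ {\bf interior} if $2^{-1/2}\leq K\leq2^{1/2}$.

\begin{lemma}
\label{lem-fidelity}
The function $F$ is nonnegative, convex, positively homogeneous and
$1$-Lipschitz. It does not increase when $\rho$ and $B$ are compressed to a
subspace, and $\|B\|\leq2F(\rho,B)+\|\rho\|$. Moreover:
\begin{enumerate}
\item Suppose $G\geq0$ and $\pm3B\leq\rho+G$. Then $F(\rho,B)\leq\tr\rho+2\tr G$,
and some interior $K$ has $\ell_K(\rho,B)\geq F(\rho,B)-\tr G$. For every
projection $q$, with $q'=1-q$,
$$
F(q'\rho q',q'Bq')\geq F(\rho,B)-2\tr q(\rho+G)-\tr G .
$$
\item For each interior $K$ there is a linear map $\Lambda_K$, of norm at most
$C$ for the nuclear norm, such that for all $\rho,B$ and $0<s\leq\frac15$,
$$
\|B-\Lambda_K\rho\|\leq Cs^{-1}(F-\ell_K)(\rho,B)+Cs(\|\rho\|+\|B\|).
$$
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\ell_1=0$ and $|\ell_K(\rho,B)|\leq\frac14\|\rho\|+\frac34\|B\|$. The
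claim on compressions follows by extending $K$ by the identity. Taking
$K=\frac12$ where $B\geq0$ and $K=2$ where $B<0$ gives
$F\geq\frac34\|B\|-\frac14\tr\rho$.

(1). Replacing $\rho$ by $\rho+G$ changes each $\ell_K$ by at most
$\frac14\tr G$, also after compression by $q'$. So it is enough to treat $G=0$.
Put $P_\pm=\rho\pm B$. By Cauchy--Schwarz,
$\|P_+^{1/2}P_-^{1/2}\|\leq\frac12\tr(KP_++K^{-1}P_-)$. If $\rho$ is invertible,
equality holds for
$$
K=P_+^{-1/2}\big(P_+^{1/2}P_-P_+^{1/2}\big)^{1/2}P_+^{-1/2}.
$$
This $K$ is interior, because $\frac12P_+\leq P_-\leq2P_+$ and the square root is
operator monotone. By continuity, whether or not $\rho$ is invertible, the
maximum is attained at an interior $K$, and
$$
F(\rho,B)=\tr\rho-\|P_+^{1/2}P_-^{1/2}\| .
$$
The same formula applies to the compressed pair, and gives
$F(q'\rho q',q'Bq')=\tr q'\rho-\|P_+^{1/2}q'P_-^{1/2}\|$. It remains to note that
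$$
\|P_+^{1/2}qP_-^{1/2}\|\leq(\tr qP_+\,\tr qP_-)^{1/2}\leq\tr q\rho .
$$

(2). Let $Y$ be a Hermitian contraction and
$E=(\rho+B)-K^{-1}(\rho-B)K^{-1}$. Then $\frac12\leq K-sY\leq2$, and expanding
the inverse gives
$$
F\geq\ell_{K-sY}\geq\ell_K+\tfrac s2\tr YE-Cs^2\|\rho-B\| .
$$
Maximizing over $Y$ bounds $\|E\|$ by the right hand side in (2). Now
$KEK=(B+KBK)-(\rho-K\rho K)$. The map $B\mapsto B+KBK$ has an inverse of norm at
most $C$, since
$$
B=\int_0^\infty e^{-tK^{-1}}K^{-1}(B+KBK)\,e^{-tK}\,dt .
$$
Let $\Lambda_K\rho$ be the image of $\rho-K\rho K$ under this inverse.
\end{proof}

\section{Choosing the measurement}
\label{sec-measurement}

In this section we prove a form of Theorem \ref{thm-structure} for tuples whose
first entry is positive. Only that entry has to be recovered from the
measurement.

Fix an integer $d\geq1$, and let $\eps,\eta,L$ be as in Theorem
\ref{thm-structure}. Let $\mathcal C$ be the cone of tuples $x=(x_0,\dots,x_d)$
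of Hermitian matrices of a given size, with $x_0\geq0$. Let $\Sigma$ be an
$\eps^2$-dense subset of the unit sphere of $\R^{d+1}$ with
$\log|\Sigma|\leq CL$. For each $v\in\Sigma$ fix an orthonormal basis
$e_{v,1},\dots,e_{v,d}$ of $v^\perp$. For a measurement $W$ with outcomes in
$\Sigma$, put
$$
\rho_v(x)=W_v(v\cdot x)W_v^*,\qquad
B_{v,l}(x)=\frac1{3\eta}W_v(e_{v,l}\cdot x)W_v^* .
$$
Let $\lambda=c_0\eta^2/L$, where the small constant $c_0=c_0(d)$ is chosen in
Lemma \ref{lem-tails}. Define
$$
\Gamma_W(x)=\sum_v\tr\rho_v(x)+\lambda H_W(x_0)
+\lambda\sum_{v,l}F\big(\rho_v(x),B_{v,l}(x)\big),\qquad
\Gamma=\sup_W\Gamma_W .
$$
Then $\Gamma$ is convex and positively homogeneous on $\mathcal C$, and
\begin{equation}
\label{eqn-Gammalip}
|\Gamma(x)-\Gamma(x')|\leq C\|x-x'\|+C\eps^2(\|x\|+\|x'\|).
\end{equation}
Indeed, this holds for each $\Gamma_W$. For the entropy term, apply
(\ref{eqn-Hlip}) twice, using $x_0+(x_0'-x_0)_+=x_0'+(x_0-x_0')_+$.

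We first show that a nearly optimal measurement labels its outcomes correctly, in
the sense of the order on matrices.

\begin{lemma}
\label{lem-tails}
Let $x\in\mathcal C$, $\|x\|\leq M$, and suppose
$\Gamma_W(x)\geq\Gamma(x)-\eps^2M$. Then there are matrices $G_v\geq0$ with
$$
\pm3B_{v,l}(x)\leq\rho_v(x)+G_v\quad\text{for all }v,l,\qquad
\sum_v\tr G_v\leq C\eps^2\eta^{-2}M .
$$
\end{lemma}
\begin{proof}
We drop $x$ from the notation. Let $G_{v,l,\pm}=(\pm3B_{v,l}-\rho_v)_+$, and let
$G_v$ be their sum over $l$ and the two signs. Let $t$ be the largest of the $2d$
numbers $\sum_v\tr G_{v,l,\pm}$. By symmetry we may suppose that it is attained
at $(1,+)$. Let $q_v$ be the support projection of $G_{v,1,+}$, and put
$r=\sum_v\tr q_v\rho_v$. Then
$$
3\sum_v\tr q_vB_{v,1}=t+r .
$$
Since $2\rho_v\geq-G_{v,1,+}-G_{v,1,-}$, we have $r\geq-t$. Put $\tau=2t+r\geq t$.
Then
\begin{equation}
\label{eqn-moved}
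\sum_v\big(\tr q_v(\rho_v+G_v)+\tr G_v\big)\leq C\tau .
\end{equation}
It suffices to prove that $\eta^2\tau\leq C\eps^2M$.

We move the part $q_v$ of each outcome to a better label. Let
$v^+=(v+\eta e_{v,1})/\sqrt{1+\eta^2}$, and choose $\phi(v)\in\Sigma$ within
$\eps^2$ of $v^+$. Let $W'_w$ be the column operator whose entries are
$(1-q_w)W_w$ and the operators $q_vW_v$ with $\phi(v)=w$. This is again a
measurement. We compare the three terms of $\Gamma_{W'}$ and $\Gamma_W$.

Put $\vartheta=1/(1+\sqrt{1+\eta^2})\in[\frac25,\frac12]$. The first term
increases by at least
$$
\sum_v\tr q_vW_v\big((v^+-v)\cdot x\big)W_v^*-\eps^2M
=\frac{\eta^2\big(\vartheta t+(1-\vartheta)(t+r)\big)}{\sqrt{1+\eta^2}}-\eps^2M,
$$
which is at least $\frac14\eta^2\tau-\eps^2M$.

For the third term, compress the outcome $w$ of $W'$ to its first entry and apply
Lemma \ref{lem-fidelity}(1). By (\ref{eqn-moved}), the sum of the $F$'s decreases
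by at most $C\tau$.

For the second term, put
$$
A_v=x_0^{1/2}W_v^*(1-q_v)W_vx_0^{1/2},\qquad
A'_v=x_0^{1/2}W_v^*q_vW_vx_0^{1/2},
$$
and $\mu=\sum\tr A_v'$. The matrix $W_vx_0W_v^*$ is a linear combination of
$\rho_v$ and the $B_{v,l}$ with bounded coefficients. So $\mu\leq C\tau$ by
(\ref{eqn-moved}). Let $A''_w=\sum_{\phi(v)=w}A'_v$. By (\ref{eqn-entropy}),
$$
\sum_w\sS(A_w'')\geq\sS\Big(\sum_vA_v'\Big)\geq\sum_v\sS(A_v')-\mu\log|\Sigma| .
$$
Applying (\ref{eqn-entropy}) and (\ref{eqn-binary}) to the block diagonal
matrices $\bigoplus A_w$ and $\bigoplus A''_w$, we obtain
\begin{align*}
\sum_w\sS(A_w+A''_w)&\geq\sum_w\sS(A_w)+\sum_w\sS(A_w'')-CL\mu-\eps^2M\\
&\geq\sum_v\sS(A_v+A_v')-CL\mu-\eps^2M .
\end{align*}
Thus $H_{W'}(x_0)\geq H_W(x_0)-CL\tau-\eps^2M$.

Altogether,
$$
\eps^2M\geq\Gamma_{W'}(x)-\Gamma_W(x)\geq\tfrac14\eta^2\tau-Cc_0\eta^2\tau
-C\eps^2M .
$$
We fix $c_0$ so that $Cc_0\leq\frac18$, and the lemma follows.
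\end{proof}

\begin{proposition}
\label{prop-measurement}
Let $x:\Omega\to\mathcal C$ be a simple function. Suppose that $\int\|x\|\leq M$
and $\gap(\Gamma,x)\leq\delta$, where $\eps^2M\leq\delta\leq\lambda M$. Then
there are a measurement $W$ and a function $\err_0\geq0$, with
$\int\err_0\leq C(LM\delta)^{1/2}$, such that for all bounded $\kappa$,
\begin{align}
\|x_0[\kappa]\|&\leq\sum_v\|W_vx_0[\kappa]W_v^*\|+\eta^{-1}\int|\kappa|\err_0,
\label{eqn-A0}\\
\sum_{v,l}\|W_v(e_{v,l}\cdot x[\kappa])W_v^*\|&\leq C\eta\,\|x[\kappa]\|
+\int|\kappa|\err_0 .
\label{eqn-B0}
\end{align}
\end{proposition}
\begin{proof}
Let $\bar x=\int x$, and choose $W$ with
$\Gamma_W(\bar x)\geq\Gamma(\bar x)-\eps^2M$. Then
$\gap(\Gamma_W,x)\leq2\delta$. Each summand of $\Gamma_W$ is convex. Hence the gap
of $H_W(x_0)$ and the gap of $\sum_{v,l}F(\rho_v,B_{v,l})$ are both at most
$2\delta/\lambda$. By (\ref{eqn-recovery}),
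\begin{equation}
\label{eqn-firsterror}
\int\|x_0-\mathcal R\mathcal Px_0\|\leq C(M\delta/\lambda)^{1/2}.
\end{equation}

Apply Lemma \ref{lem-tails} to $\bar x$. The resulting matrices satisfy
$\sum\tr G_v\leq C\delta/\lambda\leq CM$. By Lemma \ref{lem-fidelity}(1), we have
$\sum_{v,l}F(\rho_v(\bar x),B_{v,l}(\bar x))\leq CM$, and there are interior
matrices $K_{v,l}$ for which $\ell_{K_{v,l}}$ is within $\tr G_v$ of $F$ at
$(\rho_v(\bar x),B_{v,l}(\bar x))$. Since $\ell_K$ is linear,
$$
\int\sum_{v,l}(F-\ell_{K_{v,l}})\big(\rho_v(x),B_{v,l}(x)\big)
\leq C\delta/\lambda .
$$
Also $\int\sum_{v,l}F(\rho_v(x),B_{v,l}(x))\leq CM$, and therefore
$\int\sum_{v,l}\|B_{v,l}(x)\|\leq CM$. Lemma \ref{lem-fidelity}(2) with
$s=\frac15(\delta/\lambda M)^{1/2}$ now gives
\begin{equation}
\label{eqn-seconderror}
\int\sum_{v,l}\|B_{v,l}(x)-\Lambda_{K_{v,l}}\rho_v(x)\|
\leq C(M\delta/\lambda)^{1/2}.
\end{equation}
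Let $\err_0$ be $3\eta$ times the sum of the integrands in
(\ref{eqn-firsterror}) and (\ref{eqn-seconderror}). The maps $\mathcal R$ and
$\Lambda_{K_{v,l}}$ are linear and do not depend on the point of $\Omega$. So
(\ref{eqn-A0}) and (\ref{eqn-B0}) follow by integrating against $\kappa$.
\end{proof}

\section{The proof of Theorem \ref{thm-structure}}
\label{sec-structure}

We now produce a positive matrix from which $u$ can be read off. It will be a
Lagrange multiplier, close to the modulus of the column formed by the $u_j$.

\subsection*{The convex function}
Let $E_1,\dots,E_m:\C^n\to\C^{mn}$ be the coordinate inclusions. We identify
$u\in\Herm_n^m$ with the $mn\times n$ matrix $\sum E_ju_j$; its nuclear norm is
comparable to $\sum\|u_j\|$. Write $\re a=\frac12(a+a^*)$. For an $mn\times n$
matrix $V$ and an $n\times n$ matrix $P\geq0$, put
$$
x(V,P,u)=\Big(VPV^*,\ \big(\re(Vu_jE_l^*)\big)_{1\leq l,j\leq m}\Big).
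$$
This lies in the cone $\mathcal C$ of Section \ref{sec-measurement}, with
$d=m^2$.

For a sufficiently large constant $C_1$ and any Hermitian tuple $x$, put
$$
\tilde\Gamma(x)=\inf_{x'\in\mathcal C}\big(\Gamma(x')+C_1\|x-x'\|\big).
$$
By (\ref{eqn-Gammalip}), $\tilde\Gamma$ is finite, convex, positively homogeneous
and $C_1$-Lipschitz, and
\begin{equation}
\label{eqn-tilde}
\Gamma(x)-C\eps^2\|x\|\leq\tilde\Gamma(x)\leq\Gamma(x)\qquad(x\in\mathcal C).
\end{equation}
So $\tilde\Gamma(x)=\max_{y\in\mathcal Y}\langle y,x\rangle$ for the trace
pairing. Here $\mathcal Y$ is a compact convex set of Hermitian tuples
$y=(y_0,(y_{lj}))$ whose entries have operator norm at most $C_1$.

Let $\gamma>0$ be a small constant depending only on $m$. Let $\Theta$ be the
compact set of triples $\theta=(U,V,y)$, with $U,V$ of size $mn\times n$ and
$y\in\mathcal Y$, such that
\begin{equation}
\label{eqn-constraint}
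U^*U+V^*(1-2\gamma y_0)V\leq2 .
\end{equation}
Define
$$
\ell_\theta(u)=\re\tr\big((U+V)^*u\big)
+\gamma\sum_{l,j}\tr\big(y_{lj}\re(Vu_jE_l^*)\big),\qquad
\Phi=\max_{\theta\in\Theta}\ell_\theta .
$$
Then $\Phi$ is convex and positively homogeneous, and $0\leq\Phi\leq C\|\cdot\|$.
In the next two lemmas the constants do not depend on $\gamma$.

\begin{lemma}
\label{lem-polar}
Suppose that the matrix $u$ is injective and $\ell_\theta(u)=\Phi(u)$. Then
$\|U-V\|_\op$, $\|U^*U-1\|_\op$ and $\|V^*V-1\|_\op$ are at most $C\gamma$.
\end{lemma}
\begin{proof}
Put $A=1-2\gamma y_0$ and $Y=\sum_{l,j}y_{lj}E_lE_j^*$. Because the $u_j$ are
Hermitian, taking adjoints inside the trace gives
$$
\ell_\theta(u)=\re\tr(U^*u)+\re\tr\big(V^*(1+\gamma Y)u\big).
$$
Keep $y$ fixed, and consider the columns
$$
X=\frac1{\sqrt2}\begin{pmatrix}U\\A^{1/2}V\end{pmatrix},\qquad
z=\begin{pmatrix}u\\A^{-1/2}(1+\gamma Y)u\end{pmatrix}.
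$$
Then $X$ maximizes $\re\tr X^*z$ among all contractions. As $z$ is injective,
$X=z(z^*z)^{-1/2}$. Hence $V=A^{-1}(1+\gamma Y)U$ and $U^*U+V^*AV=2$, which
implies the lemma.
\end{proof}

\begin{lemma}
\label{lem-multiplier}
Let $\theta=(U,V,y)\in\Theta$ satisfy the conclusion of Lemma \ref{lem-polar}.
Let $u\in\Herm_n^m$ be arbitrary, and put $D=\Phi(u)-\ell_\theta(u)$. Then there
is $P\geq0$ such that, with $x=x(V,P,u)$,
$$
\tr P\leq C\|u\|,\qquad\|u-UP\|\leq C(D\|u\|)^{1/2},\qquad
\tilde\Gamma(x)-\langle y,x\rangle\leq D/\gamma .
$$
\end{lemma}
\begin{proof}
Keep $V$ fixed, and maximize $\ell_{(U',V,y')}(u)$ over $U'$ and
$y'\in\mathcal Y$, subject to (\ref{eqn-constraint}). This is a convex program
whose value is at most $\Phi(u)$. It is strictly feasible at $U'=0$. So there is
a Lagrange multiplier $P\geq0$ such that for all $U'$ and all $y'\in\mathcal Y$,
\begin{multline*}
\Big[\re\tr U'^*u-\tfrac12\tr U'PU'^*\Big]+\gamma\langle y',x\rangle\\
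+\Big[\re\tr V^*u+\tr P-\tfrac12\tr VPV^*\Big]\leq\Phi(u).
\end{multline*}
Taking $U'=0$ gives $\tr P\leq C\|u\|$. At $(U',y')=(U,y)$ the left hand side is
at least $\ell_\theta(u)=\Phi(u)-D$, because $\theta$ satisfies
(\ref{eqn-constraint}). Varying $y'$ alone therefore gives the third inequality.
Taking $U'=U+sE$ with $\|E\|_\op\leq1$ gives
$$
s\re\tr E^*(u-UP)\leq D+\tfrac12s^2\tr P .
$$
Optimizing over $E$ and $s$ gives the second inequality.
\end{proof}

\subsection*{Conclusion of the proof}
Let $u$ and $M>0$ be as in Theorem \ref{thm-structure}, and put
$\delta=\gap(\Phi,u)+\eps^2M$. If $\delta\geq c\eta^2M/L$, we take the empty
family of maps $T_i$ and $\err=\eta\|u\|$. So we may assume that $\delta$ is less
than a small constant times $\lambda M$. We may also assume that $u$ is simple:
approximate it within $\eps^2M$ in $L^1$, and add a constant multiple of the norm
of the difference to $\err$.

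Choose an injective tuple within $\eps^2M$ of $\int u$, and let $\theta=(U,V,y)$
attain $\Phi$ at this tuple. Then $D=\Phi(u)-\ell_\theta(u)$ satisfies
$\int D\leq C\delta$. Apply Lemma \ref{lem-multiplier} to each value of $u$. We
obtain simple functions $P$ and $x=x(V,P,u)$, with $\int\|x\|\leq CM$. The
function $\err_1=\|u-UP\|$ has integral at most $C(M\delta)^{1/2}$. Since
$\langle y,\int x\rangle\leq\tilde\Gamma(\int x)$, we have
$\gap(\tilde\Gamma,x)\leq C\delta/\gamma$. By (\ref{eqn-tilde}) the same bound
holds for $\gap(\Gamma,x)$. Proposition \ref{prop-measurement} now supplies $W$
and $\err_0$.

For $i=(v,l)$, with $v\in\Sigma$ and $1\leq l\leq m$, define
$$
T_ia=W_v\re(VaE_l^*)W_v^* .
$$
Then $\sum_i\|T_ia\|\leq C\|a\|$. Write the coordinates of $v$ as
$(v_0,(v_{lj}))$. Let $\nu_i$ be a unit vector in $\R^m$ of which $(v_{lj})_j$ is
a multiple.

By Lemma \ref{lem-polar}, for every bounded $\kappa$,
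\begin{equation}
\label{eqn-uandP}
\|u[\kappa]\|\leq C\|P[\kappa]\|+C\int|\kappa|\err_1,\qquad
\|P[\kappa]\|\leq C\|u[\kappa]\|+C\int|\kappa|\err_1 .
\end{equation}
If $\xi_i\perp\nu_i$ is a unit vector, then
$T_i(\xi_i\cdot u)=W_v(e\cdot x)W_v^*$, where $e\in v^\perp$ is the unit vector
with $e_{lj}=(\xi_i)_j$ for this $l$ and all other coordinates zero. So (B)
follows from (\ref{eqn-B0}) and (\ref{eqn-uandP}).

For (A), use the identity
$$
VPV^*=\sum_l\re(Vu_lE_l^*)+\re\big(VP(V-U)^*\big)+\re\big(V(UP-u)^*\big).
$$
We have $\|P[\kappa]\|\leq2\|VP[\kappa]V^*\|$. Hence (\ref{eqn-A0}) and Lemma
\ref{lem-polar} give
$$
\|P[\kappa]\|\leq2\sum_i\|T_iu[\kappa]\|+C\gamma\|P[\kappa]\|
+C\eta^{-1}\int|\kappa|(\err_0+\err_1),
$$
with $C$ independent of $\gamma$. We fix $\gamma$ so that $C\gamma\leq\frac12$,
and absorb the middle term. Together with (\ref{eqn-uandP}), this proves (A) with
$\err=C(\err_0+\err_1)$. \qed

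\section{Seminorms on the group}
\label{sec-seminorms}

In this section and the next, $f:\H\to\Herm_n$ is smooth and compactly supported,
and $M=\|\nabla f\|_1$. We fix $\eps=2^{-L}$ with $L$ a positive integer. The
parameter $\eta$ ranges over the $L$ powers of two in $[\eps,\frac12]$, and
$\Phi_\eta$ is the function given by Theorem \ref{thm-structure}. It is
subadditive, and hence $C$-Lipschitz. Put
$$
I_\eta(r)=\int_\H\Phi_\eta\big(\pi(\psi^{1/r})\nabla f\big)\,dg,\qquad
I=\sum_\eta I_\eta .
$$
Then $0\leq I_\eta\leq CM$. By (\ref{eqn-mollify}), the function
$\pi(\psi^{1/r'})\nabla f$ is within $C(r/r')M$ of
$\pi(\psi^{1/r'})\pi(\psi^{1/r})\nabla f$ in $L^1$. So Jensen's inequality gives
\begin{equation}
\label{eqn-monotone}
I_\eta(r')\leq I_\eta(r)+C(r/r')M\qquad(r\leq r').
\end{equation}
For a sufficiently large constant $C_0$, put
\begin{equation}
\label{eqn-delta}
\delta=I(\eps^2)-I(\eps^{-3})+C_0L\eps^2M,\qquad\cE=(LM\delta)^{1/2}.
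\end{equation}
By (\ref{eqn-monotone}), $\delta\geq\eps^2M$, and so $\cE\geq\eps M$. We extend
seminorms to tuples by summing over the components.

\begin{proposition}
\label{prop-seminorms}
For each $\eta$ there are countably many seminorms $\cN_i$ on
$L^1(\H;\Herm_n)$, and unit vectors $\nu_i\in\R^m$, with
\begin{equation}
\label{eqn-harnack}
\sum_i\cN_i(\phi)\leq C\|\phi\|_1,\qquad
\cN_i(\pi(h)\phi)\leq C(1+\eps|h|)^{Q+2}\cN_i(\phi),
\end{equation}
which have the following property. If $\phi=\pi(\kappa^\alpha)\Delta\nabla f$,
where $\kappa\in\cK$ and $1\leq\alpha\leq1/\eps$, and if $\xi_i\perp\nu_i$ are
unit vectors, then
\begin{align}
\|\phi\|_1&\leq C\sum_i\cN_i(\phi)+C\cE/\eta,\label{eqn-A1}\\
\sum_i\cN_i(\xi_i\cdot\phi)&\leq C\eta\|\phi\|_1+C\cE .\label{eqn-B1}
\end{align}
\end{proposition}
\begin{proof}
Let $\{g_a\}$ be a maximal $\eps^{-1}$-separated subset of $\H$. Normalize the
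functions $(1+\eps\,d(g_a,g))^{-Q-2}$ so that their sum is $1$, and call the
resulting functions $\mu_a$. The normalizing factor lies between two positive
constants. Hence
\begin{equation}
\label{eqn-weights}
\mu_a(gh)\leq C(1+\eps|h|)^{Q+2}\mu_a(g),\qquad
\sum_a\mu_a(g)\,d(g_a,g)\leq C/\eps .
\end{equation}
Let $u=\pi(\psi^{1/\eps^2})\nabla f$. Let $M_a$ be the integral of $\|u\|$, and
$\delta_a$ the gap of $\Phi_\eta$ at $u$, for the measure $\mu_a\,dg$. Then
$\sum M_a\leq M$. We claim that
\begin{equation}
\label{eqn-sumgaps}
\sum_a\delta_a+\eps^2M\leq\delta .
\end{equation}
Put $\tilde\psi=\psi^{\eps^3}$ and $\bar u_a=\int\mu_au$. For all $g,g'$ we have
$\int|\tilde\psi(h^{-1}g)-\tilde\psi(h^{-1}g')|\,dh\leq C\eps^3d(g,g')$. So by
(\ref{eqn-weights}),
$$
\int_\H\Big\|\pi(\tilde\psi)u(h)-\sum_a\tilde\psi(h^{-1}g_a)\bar u_a\Big\|\,dh
\leq C\eps^2M .
$$
By (\ref{eqn-mollify}) we may replace $u$ by $\nabla f$ in the first term. As
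$\Phi_\eta$ is sublinear, we obtain
$I_\eta(\eps^{-3})\leq\sum_a\Phi_\eta(\bar u_a)+C\eps^2M$. Therefore
$\sum\delta_a\leq I_\eta(\eps^2)-I_\eta(\eps^{-3})+C\eps^2M$. Using
(\ref{eqn-monotone}) for the other values of $\eta$, we get (\ref{eqn-sumgaps}).

Apply Theorem \ref{thm-structure} to $u$ on each measure space
$(\H,\mu_a\,dg)$. We obtain $T_{a,j}$, $\nu_{a,j}$ and $\err_a$. By
(\ref{eqn-sumgaps}) and Cauchy--Schwarz, $\sum_a\int\mu_a\err_a\leq C\cE$. For
$i=(a,j)$ put
$$
\cN_i(\phi)=\int_\H\mu_a(g)\|T_{a,j}\phi(g)\|\,dg .
$$
Then (\ref{eqn-harnack}) follows from (\ref{eqn-weights}).

Write $\pi(\kappa^\alpha)\Delta=\pi(\tilde\kappa)$. The kernel $\tilde\kappa$ is
a Schwartz function, with $\int|\tilde\kappa|(1+|h|)^{Q+2}\,dh\leq C$ and
$\|\nabla\tilde\kappa\|_1\leq C\alpha$. For each $g$, apply (A) and (B) to the
bounded function $h\mapsto\tilde\kappa(g^{-1}h)/\mu_a(h)$. Then multiply by
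$\mu_a(g)$, integrate in $g$, and sum over $a$. By (\ref{eqn-weights}), the error
terms are controlled by
$$
\sum_a\iint\mu_a(g)|\tilde\kappa(h)|\err_a(gh)\,dh\,dg\leq C\cE .
$$
This proves (\ref{eqn-A1}) and (\ref{eqn-B1}) with $\pi(\tilde\kappa)u$ in place
of $\phi$. Finally, by (\ref{eqn-mollify}),
$\|\pi(\tilde\kappa)u-\phi\|_1\leq C\alpha\eps^2M\leq C\cE$.
\end{proof}

\section{The estimate at one scale}
\label{sec-onescale}

We keep the notation of Section \ref{sec-seminorms}. Our goal is:

\begin{proposition}
\label{prop-onescale}
$\|\Delta f\|_1\leq CL^C\eps^{2/p}\,(M+\eps^{-2}\delta)$.
\end{proposition}

\subsection*{Rectangles and frequency bands}
Let $\cN$ be one of the seminorms $\cN_i$, or the norm $\|\cdot\|_1$. By
(\ref{eqn-harnack}), vertical convolutions are bounded for $\cN$. So is
$\pi(\kappa)$, with norm at most $C\|\kappa\|_1$, when $\kappa$ is supported in a
fixed ball.

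\begin{lemma}
\label{lem-rectangle}
If $\omega(\xi,\zeta)=1$ and $|\xi|,|\zeta|\leq1/\eps$, then for smooth compactly
supported $\phi$,
$$
\cN(\Delta\phi)\leq C\,\cN(X_\xi\Delta\phi)+C\,\cN(X_\zeta\Delta\phi).
$$
\end{lemma}
\begin{proof}
The element $\exp tZ$ is the endpoint of a horizontal path made of four segments,
which follow $\pm X_\xi$ or $\pm X_\zeta$ for time $|t|^{1/2}$. Integrating along
this path and using (\ref{eqn-harnack}), we get
$$
\cN\big((\pi(\exp tZ)-1)\Delta\phi\big)\leq C(1+|t|)^{Q+2}
\big(\cN(X_\xi\Delta\phi)+\cN(X_\zeta\Delta\phi)\big).
$$
Now use $\Delta=\Delta'\Delta$, and recall that the kernel of $\Delta'$ is a
Schwartz function of integral zero.
\end{proof}

In particular $\|\Delta f\|_1\leq CM$, so we may assume that $\eps$ is small.
From now on $\alpha$ and $\beta$ are powers of two with
$1\leq\alpha\leq\beta\leq1/\eps$. Put
$$
\cV=\|\Delta f\|_1,\qquad
b(\alpha)=\alpha^{-1}\sum_{\kappa\in\cK}\|\pi(\kappa^\alpha)\Delta\nabla f\|_1 .
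$$
Clearly $b(\alpha)\leq CM/\alpha$, and (\ref{eqn-commute}) gives
$b(\alpha)\leq C\cV$. For every power of two $\alpha_*\geq1$,
\begin{equation}
\label{eqn-bands}
\cV\leq C\sum_{\alpha\leq\alpha_*}b(\alpha)+CM/\alpha_* .
\end{equation}
To see this, note that
$\|\Delta f-\pi(\psi^{\alpha_*})\Delta f\|_1\leq CM/\alpha_*$. By
(\ref{eqn-divergence}), the difference
$(\pi(\psi^{2\alpha})-\pi(\psi^\alpha))\Delta f$ has norm at most $Cb(\alpha)$.
Finally $\pi(\psi)\Delta f=\Delta'''\pi(\psi)Z\Delta f$. Writing $Z$ as a
commutator and using (\ref{eqn-commute}), we see that this has norm at most
$Cb(1)$.

Fix $\eta$, and let $\cN_i$ be the seminorms of Proposition
\ref{prop-seminorms}. Let $\kappa\in\cK$ and $\kappa'=(X_j\kappa)^\alpha$. Then
$$
\pi(\kappa^\alpha)\Delta X_jf=-\alpha\,\pi(\kappa')\pi(\psi^\beta)\Delta f
-\alpha\,\pi(\kappa'-\kappa'*\psi^\beta)\Delta f,
$$
and $\|\kappa'-\kappa'*\psi^\beta\|_1\leq C\alpha/\beta$. So (\ref{eqn-A1}) yields
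\begin{equation}
\label{eqn-lowtohigh}
b(\alpha)\leq C\sum_i\cN_i\big(\pi(\psi^\beta)\Delta f\big)
+C\frac\alpha\beta\,\cV+C\frac{\cE}{\alpha\eta}.
\end{equation}

We will estimate the sum by Lemma \ref{lem-rectangle}. For a unit vector $\xi$,
(\ref{eqn-commute}) and (\ref{eqn-reproduce}) give
$$
X_\xi\pi(\psi^\beta)\Delta f=\pi(\psi^\beta)\Delta X_\xi f
+\beta^{-1}\Delta''\pi\big((\omega(\xi,x)\psi)^\beta\big)\Delta f .
$$
By (\ref{eqn-divergence}), the seminorm $\cN_i$ of the last term is at most
$$
C\beta^{-2}\sum_{\kappa\in\cK}\cN_i\big(\pi(\kappa^\beta)\Delta\nabla f\big).
$$
Now sum over $i$. For arbitrary unit vectors $\xi_i$ we obtain
\begin{equation}
\label{eqn-anydirection}
\sum_i\cN_i\big(X_{\xi_i}\pi(\psi^\beta)\Delta f\big)\leq C\beta\,b(\beta).
\end{equation}
For unit vectors $\xi_i\perp\nu_i$, (\ref{eqn-B1}) improves this to
\begin{equation}
\label{eqn-transverse}
\sum_i\cN_i\big(X_{\xi_i}\pi(\psi^\beta)\Delta f\big)
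\leq C(\eta\beta+\beta^{-1})\,b(\beta)+C\cE .
\end{equation}

\subsection*{The case $k\geq2$}
Identify $\R^m$ with $\C^k$. The hyperplane $\nu_i^\perp$ contains a complex
line, and hence unit vectors $\xi_i,\zeta_i$ with $\omega(\xi_i,\zeta_i)=1$.
Combining Lemma \ref{lem-rectangle}, (\ref{eqn-lowtohigh}),
(\ref{eqn-transverse}) and $b(\beta)\leq C\cV$, we get
$$
b(\alpha)\leq C\Big(\eta\beta+\frac\alpha\beta\Big)\cV+C\cE
+C\frac\cE{\alpha\eta}.
$$
Let $K\geq2$ be a power of two, and let $\alpha_*=1/(K^2\eps)$. For
$\alpha\leq\alpha_*$ take $\beta=K\alpha$ and $\eta=1/(K^2\alpha)$. Then
$b(\alpha)\leq C\cV/K+CK^2\cE$. There are at most $L$ terms in
(\ref{eqn-bands}). If $K$ is comparable to a sufficiently large multiple of $L$,
then $\alpha_*\geq1$ for small $\eps$, and
$$
\cV\leq\tfrac12\cV+CL^3\cE+CL^2\eps M .
$$
Since $\cE\leq L^{1/2}(\eps M+\delta/\eps)$, this proves Proposition
\ref{prop-onescale} for $k\geq2$.

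\subsection*{The case $k=1$}
Let $\alpha_*$ be the largest power of two not exceeding $\eps^{-1/2}$. Let
$2\leq\beta\leq\alpha_*$, and take $\eta=\beta^{-2}$. In Lemma
\ref{lem-rectangle} we use a vector of length $\beta$ orthogonal to $\nu_i$,
together with $\beta^{-1}\nu_i$. By (\ref{eqn-anydirection}) and
(\ref{eqn-transverse}),
$$
\sum_i\cN_i\big(\pi(\psi^\beta)\Delta f\big)\leq Cb(\beta)+C\beta\cE .
$$
Hence (\ref{eqn-lowtohigh}) becomes
$$
b(\alpha)\leq C\Big(b(\beta)+\frac\alpha\beta\,\cV+\frac{\beta^2}\alpha\,\cE\Big).
$$
Let $K\geq4$. If $\alpha\leq\alpha_*/K^2$, choose $\beta$ between
$\frac12\sqrt{\alpha\alpha_*}$ and $\sqrt{\alpha\alpha_*}$. Then
$\beta\geq2\alpha$, and
$$
b(\alpha)\leq C\big(b(\beta)+\cV/K+\alpha_*\cE\big).
$$
Passing from $\alpha$ to $\beta$ at least halves the quantity
$\log_2(\alpha_*/\alpha)-2$. So after at most $\log_2L$ such steps we reach a
frequency larger than $\alpha_*/K^2$, where $b\leq CK^2M/\alpha_*$. It follows
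that for all $\alpha\leq\alpha_*$,
$$
b(\alpha)\leq CL^{C_2}\big(K^2M/\alpha_*+\cV/K+\alpha_*\cE\big),
$$
where $C$ and $C_2$ do not depend on $K$. Take $K$ to be a large multiple of
$L^{C_2+1}$. Then (\ref{eqn-bands}) gives
$$
\cV\leq\tfrac12\cV+CL^C\big(\eps^{1/2}M+\eps^{-1/2}\cE\big).
$$
Using again $\cE\leq L^{1/2}(\eps M+\delta/\eps)$, we obtain Proposition
\ref{prop-onescale} for $k=1$. \qed

\section{The proof of Theorem \ref{thm-main} and its corollaries}
\label{sec-proofmain}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We may compress $f$ to the first $n$ coordinates and let $n\to\infty$, and we may
treat its Hermitian and skew-Hermitian parts separately. So assume that $f$ takes
values in $\Herm_n$. Put $r_j=2^{j/2}$ and $a_j=r_j^{-1}\|\Delta_jf\|_1$. Applying
Proposition \ref{prop-onescale} to $f\circ s_{r_j}$ and rescaling, we get
$$
a_j\leq CL^C\eps^{2/p}(M+\eps^{-2}\delta_j),\qquad
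\delta_j=I(\eps^2r_j)-I(\eps^{-3}r_j)+C_0L\eps^2M .
$$
If $j'\geq j+14L$, then $\eps^2r_{j'}\geq\eps^{-2}\cdot\eps^{-3}r_j$. So by
(\ref{eqn-monotone}),
$$
I(\eps^2r_{j'})\leq I(\eps^{-3}r_j)+CL\eps^2M .
$$
Split a set $\mathcal J$ of $N$ integers into residue classes modulo $14L$. In
each class the sum of the $\delta_j$ telescopes, up to these errors. Since
$0\leq I\leq CLM$,
$$
\sum_{j\in\mathcal J}\delta_j\leq CL^2M+CNL\eps^2M .
$$
Choosing $\eps$ comparable to $N^{-1/2}$, we conclude that
\begin{equation}
\label{eqn-weaktype}
\frac1N\sum_{j\in\mathcal J}a_j\leq C(\log N)^CN^{-1/p}M .
\end{equation}
In particular the $N$-th largest of the $a_j$ is bounded by the right hand side.
So $\|(a_j)\|_{\ell^q}\leq C(k,q)M$ for every $q>p$.

We have $(\pi(\exp tZ)-1)f=\sum_i(\pi(\exp tZ)-1)\Delta_if$ in $L^1$. By
(\ref{eqn-reproduce}), the $i$-th term has norm at most
$C\min(1,2^{-i}t)\|\Delta_if\|_1$. Hence for $4^j\leq t\leq4^{j+1}$,
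$$
t^{-1/2}\|\pi(\exp tZ)f-f\|_1\leq C\sum_{i\in\Z}2^{-|i|/2}a_{2j+i}.
$$
The first assertion follows by applying (\ref{eqn-weaktype}) to the sets
$2\mathcal J+i$. The second follows from the triangle inequality in $\ell^q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-balls}]
The discrete Heisenberg group is a cocompact lattice in $\H$, and its word metric
is bi-Lipschitz equivalent to the restriction of $d$. Suppose
$f_0:\mathcal B_r\to S_1$ is $1$-Lipschitz for $d$, satisfies $f_0(e)=0$, and
contracts no distance by a factor greater than $D$. We may assume that $r$ is
large and $D\leq\sqrt r$.

Extend $f_0$ to the ball $\{|g|\leq3cr\}$ using a smooth partition of unity
invariant under the lattice. Multiply by a cutoff function which equals $1$ on
$\{|g|\leq2cr\}$ and has gradient at most $C/r$. The resulting smooth compactly
supported map $f$ satisfies $\|\nabla f\|_1\leq Cr^Q$, and
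$$
\|f(g)-f(g')\|\geq d(g,g')/D-C\qquad(|g|,|g'|\leq2cr).
$$
Let $\mathcal J$ be the set of $j$ with $C'D\leq2^j\leq c'r$, where $C'$ is large
and $c'$ is small. Its cardinality $N$ is comparable to $\log r$. Since
$|\exp4^jZ|$ is a constant multiple of $2^j$, each integral on the left in
Theorem \ref{thm-main} is at least $cr^Q/D$. Hence $1/D\leq C(\log N)^CN^{-1/p}$,
which is the lower bound.

For the upper bound, recall that $\ell^1$ is the diagonal subspace of $S_1$, and
that finite subsets of $L^1$ and of $\ell^2$ embed isometrically in $\ell^1$. An
$N$-point space with bounded doubling constant embeds in $\ell^2$ with distortion
$O(\sqrt{\log N})$ \cite{gkl}. This covers $k\geq2$. For $k=1$, the ball
$\mathcal B_r$ embeds in $L^1$ with distortion $O((\log r)^{1/4})$ \cite{ny2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-extremal}]
Take $k=2$. The ball $\mathcal B_r$ has cardinality comparable to $r^6$ and
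bounded doubling constant. It is also bi-Lipschitz equivalent, with a constant
independent of $r$, to a space of negative type \cite{leenaor,ny1}. So the lower
bounds follow from Corollary \ref{cor-balls}. The upper bounds follow from
\cite{gkl}, and from the theorem of \cite{aln} that an $N$-point space of negative
type embeds in $\ell^2$ with distortion $O(\sqrt{\log N}\log\log N)$.
\end{proof}

\begin{thebibliography}{JRSWW18}

\bibitem[ALN08]{aln}
S.~Arora, J.~R. Lee, and A.~Naor.
\newblock Euclidean distortion and the sparsest cut.
\newblock {\em J. Amer. Math. Soc.}, 21:1--21, 2008.

\bibitem[ANT13]{ant}
T.~Austin, A.~Naor, and R.~Tessera.
\newblock Sharp quantitative nonembeddability of the Heisenberg group into
superreflexive Banach spaces.
\newblock {\em Groups Geom. Dyn.}, 7:497--522, 2013.

\bibitem[CK10a]{ckbv}
J.~Cheeger and B.~Kleiner.
\newblock Differentiating maps into $L^1$, and the geometry of BV functions.
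\newblock {\em Ann. of Math. (2)}, 171:1347--1385, 2010.

\bibitem[CK10b]{ckmono}
J.~Cheeger and B.~Kleiner.
\newblock Metric differentiation, monotonicity and maps to $L^1$.
\newblock {\em Invent. Math.}, 182:335--370, 2010.

\bibitem[CKN11]{ckn}
J.~Cheeger, B.~Kleiner, and A.~Naor.
\newblock Compression bounds for Lipschitz maps from the Heisenberg group to
$L_1$.
\newblock {\em Acta Math.}, 207:291--373, 2011.

\bibitem[EGLNN21]{eglnn}
S.~Eriksson-Bique, C.~Gartland, E.~Le~Donne, L.~Naples, and S.~Nicolussi-Golo.
\newblock Nilpotent groups and biLipschitz embeddings into $L^1$.
\newblock arXiv:2112.11402, 2021.

\bibitem[GKL03]{gkl}
A.~Gupta, R.~Krauthgamer, and J.~R. Lee.
\newblock Bounded geometries, fractals, and low-distortion embeddings.
\newblock In {\em 44th Symposium on Foundations of Computer Science}, pages
534--543, 2003.

\bibitem[Hol73]{holevo}
A.~S. Holevo.
\newblock Statistical decision theory for quantum systems.
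\newblock {\em J. Multivariate Anal.}, 3:337--394, 1973.

\bibitem[JRSWW18]{jrsww}
M.~Junge, R.~Renner, D.~Sutter, M.~M. Wilde, and A.~Winter.
\newblock Universal recovery maps and approximate sufficiency of quantum relative
entropy.
\newblock {\em Ann. Henri Poincar\'e}, 19:2955--2978, 2018.

\bibitem[KI02]{ki}
M.~Koashi and N.~Imoto.
\newblock Operations that do not disturb partially known quantum states.
\newblock {\em Phys. Rev. A}, 66:022318, 2002.

\bibitem[LN06]{leenaor}
J.~R. Lee and A.~Naor.
\newblock $L_p$ metrics on the Heisenberg group and the Goemans--Linial
conjecture.
\newblock In {\em 47th Symposium on Foundations of Computer Science}, pages
99--108, 2006.

\bibitem[LN14]{laffnaor}
V.~Lafforgue and A.~Naor.
\newblock Vertical versus horizontal Poincar\'e inequalities on the Heisenberg
group.
\newblock {\em Israel J. Math.}, 203:309--339, 2014.

\bibitem[NPS17]{nps}
A.~Naor, G.~Pisier, and G.~Schechtman.
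\newblock Impossibility of dimension reduction in the nuclear norm.
\newblock arXiv:1710.08896, 2017.

\bibitem[NY18]{ny1}
A.~Naor and R.~Young.
\newblock Vertical perimeter versus horizontal perimeter.
\newblock {\em Ann. of Math. (2)}, 188:171--279, 2018.

\bibitem[NY22]{ny2}
A.~Naor and R.~Young.
\newblock Foliated corona decompositions.
\newblock {\em Acta Math.}, 229:55--200, 2022.

\bibitem[Pis75]{pisier}
G.~Pisier.
\newblock Martingales with values in uniformly convex spaces.
\newblock {\em Israel J. Math.}, 20:326--350, 1975.

\bibitem[Win16]{winter}
A.~Winter.
\newblock Tight uniform continuity bounds for quantum entropies: conditional
entropy, relative entropy distance and energy constraints.
\newblock {\em Comm. Math. Phys.}, 347:291--313, 2016.

\end{thebibliography}

\end{document}
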